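\documentclass[12pt]{amsart}
\usepackage{amssymb}

\def\CC{{\mathbb C}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\cP{{\mathcal P}}
\def\cE{{\mathcal E}}
\def\cT{{\mathcal T}}
\def\cZ{{\mathcal Z}}
\def\vol{\operatorname{vol}}
\def\rk{\operatorname{rk}}
\def\conv{\operatorname{conv}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title[Interpolation and long edges]{Fat point interpolation on polytopes\\ with long edges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a polynomial bound in the asymptotic interpolation theorem of Alexander and Hirschowitz. If all edges of a lattice $n$-polytope have lattice length $\ge12n^2m^5$, then general points of multiplicities $\le m$, in any number, impose the expected number of conditions on the associated linear system. The same holds for forms of degree $\ge6n^2m^5(\deg X)^{n-1}$ on any $n$-dimensional complex projective variety $X$. The geometric part of the proof adapts Gubeladze's approach to convex normality. As a by-product, only finitely many Segre powers with at least three factors are secant defective.
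\end{abstract}

\maketitle

\section{Non-special linear systems}

Varieties are irreducible and defined over $\CC$. Throughout this section $n,m\ge2$.

\begin{definition}
Let $V$ be a finite dimensional space of sections of a line bundle on an $n$-dimensional variety $X$.

(a) $V$ is \emph{$m$-non-special} if, for all $r$, all $m_1,\ldots,m_r\le m$, and general points $p_1,\ldots,p_r\in X$, the members of $V$ vanishing to order $\ge m_i$ at every $p_i$ form a space of dimension
$$
\max\Big(0,\ \dim V-\sum_{i=1}^r\binom{m_i+n-1}{n}\Big).
$$

(b) A finite set $A\subset\ZZ^n$ is \emph{$m$-non-special} if the span of the monomials $z^a$, $a\in A$, on the torus $(\CC^*)^n$ is $m$-non-special.
\end{definition}

By Terracini's lemma, if the hyperplane sections of $X\subset\PP^N$ form a $2$-non-special system, then $X$ is \emph{non-defective}: all its secant varieties have the expected dimension.

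The basic general result is due to Alexander and Hirschowitz \cite{ah00}. For a projective variety $X$, an ample line bundle $L$, a line bundle $M$, and a number $m$, there is a $d_0$ such that $H^0(X,M\otimes L^d)$ is $m$-non-special for all $d\ge d_0$. The proof is a nested induction by the differential Horace method, and it does not supply a usable value of $d_0$.

Good bounds exist in special situations. In the plane the Segre--Harbourne--Gimigliano--Hirschowitz conjecture predicts a bound linear in $m$ (see \cite{ci}), and Ro\'e \cite{roe} has settled the case of at least $4m^2$ points of equal multiplicity $m$. Double points in $\PP^n$ are completely understood \cite{ah95}, and so are multiplicities $\le5$ in $\PP^3$ in degrees $\ge11$ \cite{bbcs}. For double points on toric varieties there are combinatorial sufficient conditions \cite{dr,lmr}, and Segre--Veronese varieties with all degrees $\ge3$ are non-defective apart from the Veronese exceptions \cite{abgo}. On homogeneous varieties, Taveira Blomenhofer and Casarotti \cite{bc} obtain the expected dimension unless the number of points lies in a short interval around the critical value.

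For $n\ge3$ we know of no bound on $d_0$ that is polynomial in $m$, even for $X=\PP^n$. Nor do we know of a bound valid for all toric varieties of a given dimension, even for $m=2$. This is the question we address.

\medskip\noindent{\bf Problem.} \emph{Make the Alexander--Hirschowitz theorem effective. Can $d_0$ be taken polynomial in $m$? For toric varieties, does a lower bound on the edge lengths of the polytope, depending only on $n$ and $m$, suffice?}

\medskip Both answers are positive. They follow from a statement about arbitrary dense sets of lattice points.

\begin{theorem}\label{main}
Let $K\subset\RR^n$ be a convex body containing $n$ segments of lattice length $\ge\ell$ with linearly independent rational directions. Let $0<\delta\le1$, and let $A\subset K\cap\ZZ^n$ satisfy $|A|\ge\delta\vol(K)$. If $\delta\ell\ge6n^2m^5$, then $A$ is $m$-non-special.
\end{theorem}

\begin{theorem}\label{appl}
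(a) Let $P\subset\RR^n$ be a lattice $n$-polytope with all edges of lattice length $\ge12n^2m^5$. Then $P\cap\ZZ^n$ is $m$-non-special. In particular, edge lengths $\ge384n^2$ make the projective toric variety of $P$ non-defective.

(b) Let $X\subset\PP^N$ be a projective variety of dimension $n$, and let $d\ge6n^2m^5(\deg X)^{n-1}$. Then $H^0(X,\mathcal O(d))$ is $m$-non-special, and so is its subspace cut out by the forms of degree $d$.

(c) In the Alexander--Hirschowitz theorem one can take $d_0=cm^5$, with $c$ depending only on $X,L,M$.
\end{theorem}

For $\PP^n$ the bound reads $d\ge6n^2m^5$. We do not expect the exponent $5$ to be optimal. The bound in (a) does have to grow with $n$; see Remark \ref{sharp}.

The algebraic half of the argument also applies to products of unit simplices, where symmetry takes the place of long edges.

\begin{theorem}\label{segre}
Let $n=a_1+\cdots+a_h$, where at least three of the positive integers $a_i$ are $\ge2$. If $\prod_i(a_i+1)\ge750(n+1)^3$, then the Segre variety $\PP^{a_1}\times\cdots\times\PP^{a_h}$ is non-defective.
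\end{theorem}

The powers $(\PP^a)^h$ with $h=3$ or $a=1$ are treated in \cite{li,cgg}. Together with these results, Theorem \ref{segre} leaves only finitely many powers with $h\ge3$ for which the conjectural classification of Abo, Ottaviani and Peterson \cite{aop} could fail.

\medskip Here is an outline of the proof of Theorem \ref{main}. Sections \ref{sec2}--\ref{sec4} show that no subset of $A$ carries more than its share of points, measured by its Hilbert function. We follow the method by which Gubeladze \cite{gu} proved that polytopes with long edges are normal. The discrete assertion is replaced by one that mixes lattice points with a continuous quantity and makes sense for non-lattice bodies. Its boundary part follows from the assertion in dimension $n-1$. Its deep part needs no induction and comes from covers by lattice translates of a corner parallelepiped. One difference is that we descend to projections, where \cite{gu} descends to facets.

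Section \ref{sec5} deduces the expected dimension unless the number of conditions is close to $|A|$. The stationarity argument used there goes back to \AA dlandsvik \cite{ad}; see also \cite{ne,bc}. Section \ref{sec6} closes the remaining gap. We collide fat points into a scheme in which one condition can be chosen from a pencil, and we make these choices by Rado's theorem. Collisions along a line are due to Hirschowitz \cite{hi}, and other collisions are applied to defectivity in \cite{go}. The pencil and its use appear to be new.

\subsection{Notation and terminology}
The \emph{lattice length} of a segment of rational direction is measured in units of the primitive lattice vector of that direction. Volumes are normalized so that the lattice has covolume $1$. We put $x_+=\max(x,0)$.

A \emph{staircase} is a nonempty finite set $E\subset\ZZ_+^n$, closed under decreasing coordinates. Given linear coordinates $u_1,\ldots,u_n$, let $\cP_E$ be the complex span of the monomials $u^\alpha$, $\alpha\in E$. Put
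$$
D_i(E)=1+\max_{\alpha\in E}\alpha_i,\qquad w(E)=\sum_{i=1}^nD_i(E)^2.
$$
The staircase $\Delta_k=\{\alpha:|\alpha|<k\}$ has $f_k=\binom{k+n-1}n\le k^n$ elements. The space $\cP_{\Delta_k}$ does not depend on the coordinates.

For a finite set $Y$, let $r_E(Y)$ be the dimension of the space of restrictions $\cP_E|_Y$. We call $Y$ \emph{$E$-thin} if $r_E(Y)<|E|$.

The torus $T=(\CC^*)^n$ acts on the space $\CC^A$ of functions on $A$ by $(pg)(a)=p^ag(a)$. Its invariant subspaces are the coordinate subspaces. We write $p\cP_E$ for $p(\cP_E|_A)$.

A \emph{collection} $\cE=(E_1,\ldots,E_r)$ is a finite multiset of staircases. Its \emph{degree} is $\deg\cE=\sum|E_i|$. For $x=(p_1,\ldots,p_r)\in T^r$ put
$$
W(x)=p_1\cP_{E_1}+\cdots+p_r\cP_{E_r}\subset\CC^A.
$$
The \emph{rank} $\rk\cE$ is the largest, equivalently the general, value of $\dim W(x)$. It is \emph{maximal} if it equals $\min(\deg\cE,|A|)$.

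Applying the operators $z_i\partial/\partial z_i$, one sees that $\sum c_az^a$ vanishes to order $\ge k$ at $p$ iff $(c_a)$ is orthogonal to $p\cP_{\Delta_k}$. So $A$ is $m$-non-special iff all collections formed from $\Delta_1,\ldots,\Delta_m$ have maximal rank.

\section{Balanced bodies}\label{sec2}

An \emph{$\ell$-long body} is a convex body $K$ in an $n$-dimensional real vector space, together with a lattice $\Lambda$ and linearly independent $e_1,\ldots,e_n\in\Lambda$, such that $K$ contains a translate of each segment $[0,\ell e_i]$. We use the coordinates $u_i$ dual to the $e_i$. For $n=0$ the body is a point of volume $1$.

\begin{definition}
Let $K$ be $\ell$-long and let $E$ be a staircase. We call $K$ \emph{$E$-balanced} if
\begin{equation}\label{bal}
|Y|\le2\vol(K)\,\frac{r_E(Y)}{|E|}\qquad\text{for all}\ Y\subset K\cap\Lambda.
\end{equation}
We call $K$ \emph{boundary $E$-balanced with factor $\eta$} if every $E$-thin $Y$ satisfies (\ref{bal}) with the right hand side multiplied by $\eta$.
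\end{definition}

Let $\pi_i$ be the projection along $e_i$. Equip $K^i=\pi_i(K)$ with the lattice $\pi_i(\Lambda)$ and the vectors $\pi_i(e_j)$, $j\ne i$. It is again $\ell$-long. Let $E^i=\{\alpha\in E:\alpha_i=0\}$, viewed as a staircase in the other $n-1$ coordinates.

\begin{lemma}\label{proj}
(a) $\vol(K^i)\le\frac n\ell\vol(K)$. Consequently, $\vol(K)\ge\ell^n/n!$.

(b) $|E|\le D_i(E)|E^i|$, \ $w(E^i)\le w(E)$, \ and \ $r_{E^i}(\pi_iY)\le r_E(Y)$.
\end{lemma}

\begin{proof}
(a) The volume of $K$ is the integral over $K^i$ of the lattice length of the fibres. This function is concave, nonnegative, and somewhere $\ge\ell$. So the integral is at least the volume of a cone of height $\ell$ over $K^i$. The second inequality follows by induction.

(b) Every line in the $i$th direction that meets $E$ also meets $E^i$, and it contains at most $D_i(E)$ points of $E$. This gives the first inequality, and the second is clear. The third holds because $\pi_i$ pulls $\cP_{E^i}$ back into $\cP_E$.
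\end{proof}

\section{Balance in dimension $n-1$ $\Longrightarrow$ boundary balance in dimension $n$}\label{sec3}

A thin set is a union of $n$ sets, each no thicker than a boundary layer in one of the directions $e_i$. This is the usual argument for the Schwartz--Zippel lemma.

\begin{lemma}\label{layers}
Every $E$-thin set $Y$ is a union $Y_1\cup\cdots\cup Y_n$, where $Y_i$ has fewer than $D_i(E)$ points on each line parallel to $e_i$.
\end{lemma}

\begin{proof}
Choose a nonzero $q_0\in\cP_E$ vanishing on $Y$. Let $q_i$ be the leading coefficient of $q_{i-1}$ as a polynomial in $u_i$. Then $q_i$ involves only $u_{i+1},\ldots,u_n$, and $q_n$ is a nonzero constant. Hence the sets
$$
Y_i=\{y\in Y:\ q_{i-1}(y)=0,\ q_i(y)\ne0\}
$$
cover $Y$. On a line parallel to $e_i$ and meeting $Y_i$, the function $q_i$ is a nonzero constant. So $q_{i-1}$ restricts there to a nonzero polynomial of degree $<D_i(E)$.
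\end{proof}

\begin{lemma}\label{boundary}
If $K^i$ is $E^i$-balanced for every $i$, then $K$ is boundary $E$-balanced with factor $nw(E)/\ell$.
\end{lemma}

\begin{proof}
Let $Y\subset K\cap\Lambda$ be thin, and write $D_i=D_i(E)$. By Lemmas \ref{layers} and \ref{proj},
$$
|Y_i|\le D_i|\pi_iY|\le2D_i\vol(K^i)\frac{r_{E^i}(\pi_iY)}{|E^i|}\le\frac{nD_i^2}\ell\cdot2\vol(K)\frac{r_E(Y)}{|E|}.
$$
Now sum over $i$.
\end{proof}

\section{Deep covers by corner parallelepipeds}\label{sec4}

The next lemma rests on the observation behind \cite[Lemma 4.1]{gu}: the parallelepiped spanned by the $e_i$ fits into a small homothetic copy of $K$.

\begin{lemma}\label{deep}
If $K$ is $\ell$-long and $\ell\ge2n^2$, then
$$
\tfrac12\vol(K)\le|K\cap\Lambda|\le2\vol(K).
$$
\end{lemma}

\begin{proof}
Let $\Box=\sum_i[0,e_i]$ and $\varepsilon=n/\ell$. Each $[0,e_i]$ has a translate in $\frac1\ell K$, so $c+\Box\subset\varepsilon K$ for some $c$. The lattice translates of $\Box$ cover the space. Hence $c+\Box$ contains a measurable fundamental domain $\Phi$ for $\Lambda$.

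The sets $z+\Phi$, $z\in K\cap\Lambda$, are disjoint and lie in $(1+\varepsilon)K$. If $y\in(1-\varepsilon)K$, then $y+\Phi\subset K$, and $y+\Phi$ contains a lattice point. So the sets $z-\Phi$, $z\in K\cap\Lambda$, cover $(1-\varepsilon)K$. Thus
$$
(1-\varepsilon)^n\vol(K)\le|K\cap\Lambda|\le(1+\varepsilon)^n\vol(K),
$$
and $n\varepsilon\le\frac12$ gives the claim.
\end{proof}

\begin{corollary}\label{balanced}
If $K$ is $\ell$-long and $\ell\ge\max(2n^2,nw(E))$, then $K$ is $E$-balanced, and it is boundary $E$-balanced with factor $nw(E)/\ell$.
\end{corollary}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. The hypothesis passes to $K^i$ and $E^i$. So Lemma \ref{boundary} gives the second claim. As the factor is $\le1$, it also gives (\ref{bal}) for thin sets. For all other sets $r_E(Y)=|E|$, and (\ref{bal}) follows from Lemma \ref{deep}.
\end{proof}

\section{Recursion rules for ranks}\label{sec5}

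Fix a nonempty finite set $A\subset\ZZ^n$. Call it \emph{$E$-spread} if
\begin{equation}\label{spread}
|Y|\le\frac{|A|}3\cdot\frac{r_E(Y)}{|E|}\qquad\text{for every $E$-thin}\ Y\subset A.
\end{equation}
In this section $\cT$ is a finite set of staircases, and $A$ is $E$-spread for all $E\in\cT$. All collections are formed from members of $\cT$. We write $\cE+j\cT$ for $\cE$ with $j$ further copies of each member of $\cT$.

Let $\kappa(\cE,E)$ be the dimension of $W(x)\cap p\cP_E$ for general $x$ and $p$. By $T$-equivariance one may take $p=1$. This number lies between $0$ and $|E|$, and it does not decrease when $\cE$ is enlarged.

\begin{lemma}\label{stationary}
If $\kappa(\cE,E)=\kappa(\cE+\cT,E)$ for all $E\in\cT$, then $\cE$ has maximal rank.
\end{lemma}

\begin{proof}
Fix $E\in\cT$ and consider the rational map $x\mapsto W(x)\cap\cP_E|_A$ to a Grassmannian. Let $x$ be general, and obtain $x'$ by replacing one coordinate $p_i$ with a general $p'$. The space $W(x)+p'\cP_{E_i}$ contains both $W(x)$ and $W(x')$. By hypothesis, all three spaces meet $\cP_E|_A$ in the same dimension, hence in the same subspace. So the map is independent of each coordinate, and it has a constant value $N_E$.

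By equivariance, for general $x$ and $p$,
\begin{equation}\label{NE}
W(x)\cap p\cP_E=pN_E.
\end{equation}
Therefore a general $W(x)$ contains the span $N$ of all $pN_E$, where $p\in T$ and $E\in\cT$. This span is $T$-invariant. So it consists of the functions vanishing on some subset $Y\subset A$.

Since $pN_E\subset N\subset W(x)$, equation (\ref{NE}) shows that the restrictions of $W(x)$ and $p\cP_E$ to $Y$ meet in $0$. The same then holds for every subcollection of $\cE$. Adding the members of $\cE$ one at a time, we find that the spaces $(p_i\cP_{E_i})|_Y$ form a direct sum. Hence
\begin{equation}\label{direct}
\sum_ir_{E_i}(Y)\le\min(|Y|,\rk\cE).
\end{equation}

If $Y$ is empty, then $\rk\cE=|A|$. If $Y$ is $E$-thin for no $E\in\cT$, then (\ref{direct}) gives $\rk\cE=\deg\cE$.

Suppose finally that $Y$ is nonempty and thin for some member of $\cT$. Then $|Y|\le|A|/3$, so the inequality in (\ref{spread}) holds for every $E\in\cT$. By (\ref{direct}),
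$$
|Y|\ge\sum_ir_{E_i}(Y)\ge\frac{3|Y|}{|A|}\deg\cE,
$$
that is, $\deg\cE\le|A|/3$. But $\deg\cE\ge\dim N\ge2|A|/3$, a contradiction.
\end{proof}

\begin{corollary}\label{near}
Let $s\ge\sum_{E\in\cT}|E|$ be an integer.

(a) If $\deg\cE\le|A|-s^2$, then $\rk\cE=\deg\cE$.

(b) If $\deg\cE\ge|A|+s^2$, then $\rk\cE=|A|$.

(c) In all cases $\rk\cE\ge\min(\deg\cE,\ |A|-s^2-s)$.
\end{corollary}

\begin{proof}
The integers $\sum_{E\in\cT}\kappa(\cE+j\cT,E)$ lie in $[0,s]$ and do not decrease with $j$. So two consecutive ones agree, at $j$ and $j+1$ with $j\le s$. By Lemma \ref{stationary}, $\cE+j\cT$ has maximal rank.

(a) The collection $\cE+j\cT$ has degree $\le|A|$. So its rank equals its degree, and the same follows for $\cE$.

(b) Let $\cT'$ consist of the staircases that occur more than $s$ times in $\cE$. Obtain $\cE'$ by deleting $s$ copies of each of them and all copies of the others. Then $\deg\cE'\ge|A|$. The first paragraph, applied to $\cE'$ and $\cT'$, gives a subcollection $\cE'+j\cT'$ of $\cE$ of rank $|A|$.

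(c) Delete members one at a time until (a) applies.
\end{proof}

\section{Pencils of collisions}\label{sec6}

For staircases $E$ and $E'$, let $E+_iE'$ be the staircase whose rows in the $i$th direction have as lengths the sums of the corresponding row lengths of $E$ and $E'$. The following is the collision lemma of \cite{hi} in dual form.

\begin{lemma}\label{collide}
For every subspace $W\subset\CC^A$ and every $p\in T$, there is a $p'\in T$ with
$$
\dim(W+p\cP_E+p'\cP_{E'})\ge\dim(W+p\cP_{E+_iE'}).
$$
\end{lemma}

\begin{proof}
Consider a row with lengths $\lambda$ in $E$ and $\lambda'$ in $E'$. For $\tau\ne0$, the functions
$$
u_i^j\quad(j<\lambda),\qquad\exp(\tau u_i)\,u_i^j\quad(j<\lambda')
$$
span the solutions of $\partial^\lambda(\partial-\tau)^{\lambda'}y=0$, where $\partial=d/du_i$. For $\tau=0$ the solutions are the polynomials of degree $<\lambda+\lambda'$. Solutions with fixed initial data depend continuously on $\tau$.

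Thus every element of $\cP_{E+_iE'}$ is a pointwise limit of elements of $\cP_E+\exp(\tau u_i)\cP_{E'}$ as $\tau\to0$. The function $\exp(\tau u_i)$ is a character of $\ZZ^n$, that is, a point of $T$. Lower semicontinuity of rank finishes the proof.
\end{proof}

Let $n\ge2$ and $k\ge1$. Put
$$
S_k=\Delta_k+_1(\underbrace{\Delta_k+_2\cdots+_2\Delta_k}_{k}),\qquad|S_k|=(k+1)f_k.
$$
Write exponents as $(a,b,\gamma)\in\ZZ_+\times\ZZ_+\times\ZZ_+^{n-2}$. Then $S_k$ is given by $a<\lambda(b,\gamma)$, where
$$
\lambda(b,\gamma)=(k-b-|\gamma|)_++(k-\lfloor b/k\rfloor-|\gamma|)_+.
$$
When $b$ increases by $1$, each summand drops by at most $1$. The first drops only if $b+|\gamma|\le k-1$, and the second only if $k$ divides $b+1$. So there is exactly one drop by $2$, from $\lambda(k-1,0)=k+1$ to $\lambda(k,0)=k-1$. Moreover, $\lambda(k+1,0)=k-1$. Therefore
$$
S_k^-=S_k\setminus\{(k,k-1,0)\}\qquad\text{and}\qquad S_k^+=S_k\cup\{(k-1,k,0)\}
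$$
are staircases, and the row lengths of $S_k^+$ never drop by more than $1$ when $b$ increases by $1$.

\begin{lemma}\label{pencil}
For every subspace $W\subset\CC^A$, every $p\in T$, and every $v\in\cP_{S_k^+}$, there are $p_0,\ldots,p_k\in T$ with
$$
\dim\Big(W+\sum_{j=0}^kp_j\cP_{\Delta_k}\Big)\ge\dim\big(W+p\cP_{S_k^-}+\CC pv\big).
$$
\end{lemma}

\begin{proof}
Put $\cP=\cP_{S_k^+}$. Let $\varphi$ and $\psi$ be the functionals on $\cP$ giving the coefficients of $u_1^{k-1}u_2^k$ and $u_1^ku_2^{k-1}$. Then $\ker\varphi=\cP_{S_k}$ and $\ker\varphi\cap\ker\psi=\cP_{S_k^-}$.

By the bound on the drops, $\cP$ is stable under the substitutions $g_\tau:u_1\mapsto u_1+\tau u_2$. The functional $\varphi_\tau=\varphi\circ g_\tau$ is a polynomial in $\tau$ that begins with $\varphi+k\tau\psi$. So the linear span of the $\varphi_\tau$ contains $\varphi$ and $\psi$.

Choose a nonzero $\theta\in\CC\varphi+\CC\psi$ with $\theta(v)=0$. Its kernel contains $\cP_{S_k^-}+\CC v$. Put $Q=\{q\in\cP:pq\in W\}$. For any nonzero functional $\chi$ on $\cP$,
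$$
\dim(W+p\ker\chi)=\dim(W+p\cP)-
\begin{cases}1&\text{if}\ \chi|_Q=0,\\0&\text{otherwise.}\end{cases}
$$
If $\theta|_Q\ne0$, then $\varphi_\tau|_Q\ne0$ for some $\tau$. In either case, some $\tau$ satisfies
$$
\dim(W+p\ker\varphi_\tau)\ge\dim(W+p\ker\theta).
$$
Now $\ker\varphi_\tau=g_{-\tau}\cP_{S_k}$ is the space $\cP_{S_k}$ formed in other linear coordinates, and $\cP_{\Delta_k}$ does not depend on the coordinates. Applying Lemma \ref{collide} $k$ times in those coordinates splits it into $k+1$ copies of $\cP_{\Delta_k}$.
\end{proof}

We use Rado's theorem on independent transversals in the following form \cite[Sect. 11.2]{ox}. For subspaces $W,L_1,\ldots,L_t$ of a finite dimensional vector space,
\begin{equation}\label{rado}
\max_{v_i\in L_i}\dim\Big(W+\sum_{i=1}^t\CC v_i\Big)=\min_{I\subset\{1,\ldots,t\}}\Big(\dim\Big(W+\sum_{i\in I}L_i\Big)+t-|I|\Big).
\end{equation}

\begin{lemma}\label{exact}
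Suppose $\cT$ contains $S_k^-$ and $S_k^+$, and statements (a)--(c) of Corollary \ref{near} hold for $\cT$ and an integer $s\ge2$. Then every collection $\cZ$ of members of $\cT$ with at least $5(k+1)s^2$ copies of $\Delta_k$ has maximal rank.
\end{lemma}

\begin{proof}
By (a) we may assume $\deg\cZ>|A|-s^2$. Put $t=5s^2$, and remove $(k+1)t$ copies of $\Delta_k$ from $\cZ$. For $0\le i\le t$, let $\cZ_i$ be the result of then adding $t-i$ copies of $S_k^-$ and $i$ copies of $S_k^+$. We have
$$
\deg\cZ_i=\deg\cZ-t+2i.
$$

Let $W$ be a general space attached to $\cZ_0$, with the $t$ added members placed at $p_1,\ldots,p_t$. Put $L_j=p_j\cP_{S_k^+}$, and choose $v_j\in L_j$ attaining the maximum in (\ref{rado}). By Lemma \ref{pencil}, each space $p_j\cP_{S_k^-}+\CC v_j$ in turn can be replaced with $k+1$ spaces of the form $p\cP_{\Delta_k}$, without lowering the total dimension. Hence
$$
\rk\cZ\ge\min_{0\le i\le t}\big(\rk\cZ_i+t-i\big).
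$$
If $t-i\ge s^2+s$, then (c) gives $\rk\cZ_i+t-i\ge\min(\deg\cZ,|A|)$. If $t-i<s^2+s$, then
$$
\deg\cZ_i=\deg\cZ+t-2(t-i)>|A|+2s^2-2s\ge|A|+s^2,
$$
and (b) gives $\rk\cZ_i=|A|$.
\end{proof}

\section{Proof of the main results}

\subsection{Proof of Theorem \ref{main}}
The body $K$ is $\ell$-long, with $e_1,\ldots,e_n$ the primitive vectors along the given segments. Let $E$ be one of the staircases $\Delta_k$ or $S_k^\pm$ with $k\le m$. Then $D_1(E)\le2m$, $D_2(E)\le m^2$, and $D_i(E)\le m$ for $i\ge3$. So
$$
w(E)\le m^4+(n+2)m^2\le nm^4.
$$
Thus Corollary \ref{balanced} applies. For every $E$-thin $Y\subset A$ it gives
$$
|Y|\le\frac{2n^2m^4}{\ell}\vol(K)\frac{r_E(Y)}{|E|}\le\frac{2n^2m^4}{\delta\ell}\,|A|\,\frac{r_E(Y)}{|E|}.
$$
Hence $A$ is $E$-spread.

Put $f=f_m$ and $s=4mf$. For each $k\le m$, the members of
$$
\cT_k=\{\Delta_1,\ldots,\Delta_m,S_k^-,S_k^+\}
$$
have total size at most $(3m+2)f\le s$. So Corollary \ref{near} holds for $\cT_k$ and $s$. By Lemma \ref{proj}(a) and $f\le m^n$,
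\begin{equation}\label{size}
|A|\ge\frac{\delta\ell^n}{n!}\ge\Big(\frac{\delta\ell}n\Big)^n\ge(6n)^nm^{5n}\ge144m^{3n+4}\ge144m^4f^3.
\end{equation}

Let $\cZ$ be a collection formed from $\Delta_1,\ldots,\Delta_m$. If some $\Delta_k$ occurs at least $5(k+1)s^2$ times, then $\cZ$ has maximal rank by Lemma \ref{exact}. Otherwise
$$
\deg\cZ<5s^2f\sum_{k=1}^m(k+1)=40m^3(m+3)f^3\le100m^4f^3\le|A|-s^2,
$$
and Corollary \ref{near}(a) applies.\qed

\subsection{Proof of Theorem \ref{appl}}
(a) Among the edges at a vertex of $P$ there are $n$ with linearly independent directions. By Lemma \ref{deep}, Theorem \ref{main} applies to $A=P\cap\ZZ^n$ with $\delta=\frac12$.

For the other parts we use the standard degeneration to leading monomials, as in the theory of Okounkov bodies \cite{lm}. Let $\Sigma=\conv(0,\varepsilon_1,\ldots,\varepsilon_n)$ be the unit simplex.

\begin{lemma}\label{degen}
Suppose all nonzero members of $V$ vanish to order $\le\ell$ at a smooth point $o\in X$. Then there is a set $A\subset\ell\Sigma\cap\ZZ^n$ with $|A|=\dim V$ and the following property: if $A$ is $m$-non-special, then so is $V$.
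\end{lemma}

\begin{proof}
Expand the members of $V$ in local analytic coordinates $z_1,\ldots,z_n$ at $o$. Order the exponents by total degree, and then lexicographically. Let $A$ be the set of smallest exponents of the nonzero members. Then $A\subset\ell\Sigma$, and $V$ has a basis $s_a=z^a+(\text{larger terms})$, $a\in A$.

Put $\omega_i=1+\varepsilon^i$ with $\varepsilon>0$ small. Then $a$ is the unique exponent of least $\omega$-weight in $s_a$. So, as $\tau\to0^+$,
$$
\tau^{-\langle\omega,a\rangle}s_a(\tau^{\omega_1}z_1,\ldots,\tau^{\omega_n}z_n)\longrightarrow z^a
$$
locally uniformly on $\CC^n$, together with all derivatives. If the monomials $z^a$ have an interpolation matrix of maximal rank at some points of the torus, then so does $V$ at the rescaled points, for small $\tau$. Maximal rank is a Zariski open condition on the points.
\end{proof}

The multiplicity of a divisor on $X\subset\PP^N$ at a smooth point of $X$ is at most the degree of the divisor.

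(b) We may thus take $\ell=d\deg X$ in Lemma \ref{degen}. A finite linear projection $X\to\PP^n$ shows that both spaces have dimension $\ge\binom{d+n}n\ge d^n/n!$. Apply Theorem \ref{main} with $K=\ell\Sigma$ and $\delta=(\deg X)^{-n}$.

(c) Fix a projective embedding of $X$. There are $c_1,c_2>0$ such that, for all large $d$, the divisors of $M\otimes L^d$ have degree $\le c_1d$ and $h^0(M\otimes L^d)\ge c_2d^n$. Apply Lemma \ref{degen} and Theorem \ref{main} with $\ell=c_1d$, $K=\ell\Sigma$, and $\delta=\min(1,n!\,c_2/c_1^n)$.\qed

\subsection{Proof of Theorem \ref{segre}}
Let $A$ be the vertex set of the product of unit simplices of dimensions $a_1,\ldots,a_h$, where $a_1,a_2,a_3\ge2$. The connected group $G=\prod GL_{a_i+1}$ acts irreducibly on $\CC^A=\bigotimes\CC^{a_i+1}$, and its image contains that of $T$. The spaces $g\cP_{\Delta_2}$, $g\in G$, are the affine tangent spaces of the Segre variety. We now define ranks with points of $G$ in place of points of $T$, and we take $\cT=\{\Delta_2,S_2^-,S_2^+\}$.

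We first choose coordinates such that $\cP_{S_2^+}$ restricts injectively to $A$. This space is spanned by the polynomials of degree $\le1$, the quadrics $u_1F+u_2F'$ with $F,F'$ linear forms, and the cubic forms in $u_1,u_2$. Let $U_i$ be the space of linear forms in the $i$th block of variables. The functions on $A$, filtered by degree, have associated graded ring $\bigotimes_i(\CC\oplus U_i)$, with $U_i^2=0$. It is enough to check injectivity there, in degrees $2$ and $3$.

Choose linearly independent $x_i,y_i\in U_i$ for $i=1,2,3$, and put $u_1=x_1+x_2+x_3$ and $u_2=y_1+y_2+y_3$. The component of a binary cubic in $U_1\otimes U_2\otimes U_3$ is its polarization, which settles degree $3$.

Suppose $u_1F+u_2F'$ maps to $0$, and let $F_j,F'_j\in U_j$ be the components of $F,F'$. The components in $U_i\otimes U_j$ with $i\le3$, $j\ne i$, show that $F_j=F'_j=0$ for $j>3$. They also show that, for $j\le3$, we have $(F_j,F'_j)^{\mathsf T}=B_j(x_j,y_j)^{\mathsf T}$ with $2\times2$ matrices satisfying $B_j+B_i^{\mathsf T}=0$ for $i\ne j$. Hence $B_1=B_2=B_3$ is skew-symmetric. So $(F,F')$ is proportional to $(u_2,-u_1)$, and the quadric is zero.

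Now Lemma \ref{stationary} holds without the assumption (\ref{spread}). Indeed, the first part of its proof gives a $G$-invariant subspace $N$, which must be $0$ or $\CC^A$. In the first case the injectivity just proved gives $\rk\cE=\deg\cE$. In the second case $\rk\cE=|A|$.

Corollary \ref{near} follows as before, with $s=(n+1)+(3n+2)+(3n+4)=7(n+1)$. Lemma \ref{pencil} holds with $g\in G$ in place of $p$, as one sees by applying it to $g^{-1}W$. Hence Lemma \ref{exact} holds as well.

Consider $r$ double points. If $r\ge15s^2$, then Lemma \ref{exact} gives maximal rank. Otherwise their degree is less than $735(n+1)^3\le|A|-s^2$, and Corollary \ref{near}(a) applies.\qed

\begin{remark}\label{sharp}
(a) Edge lengths $\ell<(n-1)/\ln(n+1)$ do not suffice for non-defectivity. Let
$$
P=\conv\big([0,\ell N]^{n-1}\times\{0\},\ (0,\ldots,0,\ell)\big),
$$
whose edges have lattice length $\ge\ell$. Let $A=P\cap\ZZ^n$, and let $A_0$ be the set of lattice points of the base. As $N\to\infty$,
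$$
\frac{|A\setminus A_0|}{|A_0|}\longrightarrow\sum_{j=1}^\ell\Big(1-\frac j\ell\Big)^{n-1}\le\frac1{\exp\big(\frac{n-1}\ell\big)-1}<\frac1n.
$$
Polynomials supported on $A_0$ do not involve $z_n$, so a double point imposes at most $n$ conditions on them. For large $N$, a nonzero such polynomial is therefore singular at any $\lceil|A|/(n+1)\rceil$ given points, although none is expected.

(b) For $n\ge4$ one can replace $m^5$ by $m^4$ in Theorems \ref{main} and \ref{appl}. The fifth power was needed only in (\ref{size}), and $4n\ge3n+4$ in this range.
\end{remark}

\noindent\emph{Notice.} The theorem of \cite{ah00} also holds in positive characteristic in dimensions $\ge2$. Our proof uses characteristic $0$, and we claim no bound in that setting.

\end{document}
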